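\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\les}{\lessapprox}
\newcommand{\ges}{\gtrapprox}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Scale invariant maximal estimates on the circle]{Scale invariant maximal estimates on the circle\\and Carleson's convergence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the scale-invariant $L^p$ bound for the Schr\"odinger maximal function on the circle for all $p>\frac{14}3$; the Strichartz estimates reach only $p=6$. We deduce that periodic solutions with data in $H^s$ converge almost everywhere to their data whenever $s>\frac27$. This lowers the exponent $\frac13$ of Moyua and Vega.
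\end{abstract}

\maketitle

\section{Introduction}

Let $\T:=\R/\Z$ and $e(x):=e^{2\pi ix}$. In suitable units of time, the solution of the linear Schr\"odinger equation on $\T$ with initial data $f$ is
$$
e^{it\Delta}f(x)=\sum_{\xi\in\Z}\hat f(\xi)\,e(\xi x-\xi^2t).
$$
This paper concerns the Strichartz norm $L^p_xL^\infty_t$ of this solution, that is, the $L^p$ norm of the maximal function
$$
\mathcal Mf(x):=\sup_{t\in[0,1]}|e^{it\Delta}f(x)|.
$$

Our main result reads as follows.

\begin{theorem}[Scale-invariant maximal estimates]\label{T:max}
Let $\frac{14}3<p<\infty$. Then
\begin{equation}\label{E:max}
\|\mathcal Mf\|_{L^p(\T)}\lesssim_p\|f\|_{H^{\frac12-\frac1p}(\T)}
\end{equation}
for all trigonometric polynomials $f$.
\end{theorem}

The regularity in \eqref{E:max} cannot be lowered, since it is already required by Sobolev embedding at $t=0$. The estimate is false for $p<4$ and is expected to hold for all $p>4$; see \cite{Demeter,MV}. We do not reach this conjectured range.

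For $p>6$, one obtains \eqref{E:max} by combining the scale-invariant $L^p_{t,x}$ Strichartz estimates of Bourgain \cite{B93} and Killip--Vi\c{s}an \cite{KV} with Bernstein's inequality in time. The same reasoning applies on $\T^d$ down to the exponent $\frac{2(d+2)}d$, and for $d\geq2$ it has recently been shown that this exponent cannot be lowered \cite{CGZ,FT}. On the circle, too, it is the limit of arguments that use only the convexity of $\xi\mapsto\xi^2$, such as decoupling \cite{BD}; see \cite{FRW}. Any improvement must therefore be arithmetic.

Like \cite{B93,Demeter,KV}, we pass by duality to the kernel of the propagator, which is large only near rational points $(\frac aq,\frac bq)$. Here is the rest of the argument in the model case. At frequency $N$, suppose we have about $N$ space-time points with $\frac1N$-separated positions, and that all their differences lie near rational points with $q\sim Q=N/W$. By the large sieve, the points occupy at most about $Q$ times, so each time carries $m\geq W$ positions. Every denominator used at a given time must nearly annihilate all differences of these positions. An inverse theorem (Lemma~\ref{L:inverse}) shows that such denominators are either very scarce or confined to a single Bohr set $\{q:\|q\theta\|\leq\frac1{mW}\}$. In the second case we count triangles of times. Their three denominators satisfy a multiplicative congruence, and inside Bohr sets this congruence can be controlled by the divisor bound (Lemma~\ref{L:congruence}). The leading term permits $Q^2m^{-2}W^{-4}$ triangles on each edge, whereas $N/m$ are needed. This forces $W^7\lesssim N$, which is the source of our exponents. Much of the work below goes into allowing for common factors among the denominators, and for the possibility that only a small proportion of the differences are nearly rational.

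The earlier work closest to ours is the following:\\
$\bullet$\;On $\R$, almost everywhere convergence to the initial data holds for all $f\in H^s$ exactly when $s\geq\frac14$, by Carleson \cite{Carleson} and Dahlberg--Kenig \cite{DK}. On $\R^d$ the threshold is $\frac d{2(d+1)}$; see \cite{B16,DGL,DZ}.\\
$\bullet$\;On $\T$, Moyua and Vega \cite{MV} proved the $L^6$ maximal estimate, and hence convergence, for $s>\frac13$. They also showed that maximal estimates require $s\geq\frac14$. The weak $L^6$ estimate of \cite{DFGGL} refines the first result but does not change the exponent $\frac13$.\\
$\bullet$\;On $\T^d$, convergence holds for $s>\frac d{d+2}$; see Compaan--Luc\`a--Staffilani \cite{CLS}. Cen--Gao--Zhang \cite{CGZ} and Gottlieb Fenves--Tan \cite{FT} showed that this is the threshold when $d\geq2$. The circle is thus the one standard torus whose threshold is unknown.\\
$\bullet$\;Barron \cite{Barron} and Baker \cite{Baker} established the conjectured bound for Weyl sums, whose Fourier coefficients are constant.\\
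$\bullet$\;For general $L^2$-normalized data at frequency $N$, Demeter \cite{Demeter} proved the conjectured level set estimate at heights above $N^{7/20}$. We adopt his formulation of the problem in terms of a graph. The height that decides convergence for $s$ near $\frac13$ is $N^{1/3}$, which lies below his range.

Our application of the maximal estimates is to Carleson's problem on the circle.

\begin{theorem}[Pointwise convergence]\label{T:conv}
Let $\frac27<s\leq\frac12$ and $f\in H^s(\T)$. Then for all $x$ outside a set of Hausdorff dimension at most $\frac73(1-2s)<1$, the functions $e^{it\Delta}P_{\leq N}f(x)$ converge uniformly in $t$ as $N\to\infty$ through dyadic values. In particular, with the solution defined by this limit,
$$
\lim_{t\to0}e^{it\Delta}f(x)=f(x)\qtq{for almost every}x\in\T.
$$
\end{theorem}

For comparison, Eceizabarrena and Luc\`a \cite{EL} placed the largest possible dimension of the divergence set between $2-4s$ and $3-6s$.

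\subsection{Notation and useful lemmas}
Fix a smooth cutoff $0\leq\phi\leq1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For dyadic $N\geq1$, let $P_{\leq N}$ be the multiplier with symbol $\phi(\xi/N)$. We put $P_1:=P_{\leq1}$ and $P_N:=P_{\leq N}-P_{\leq N/2}$ for $N\geq2$.

We write $\|x\|$ for the distance from $x$ to $\Z$. For real $Q\geq\frac12$, the notation $q\sim Q$ means that $q$ is an integer in $[Q,2Q)$. The \emph{$\beta$-arcs} are the members of the partition of $\T$ into $\lceil1/\beta\rceil$ equal half-open arcs.

Throughout, $\eta>0$ is small, $N$ is large in terms of $\eta$, and
$$
G:=N^\eta.
$$
We write $A\les B$ if $A\leq G^CB$ for an absolute constant $C$, and $A\approx B$ if $A\les B\les A$. All integers and cardinalities that occur are at most $N^{O(1)}$. So we may assume that the values of the divisor function and the powers of $\log N$ that we meet are at most $G^{\eta/10}$. Two integers are called \emph{nearly coprime} if their greatest common divisor is at most $G$.

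The first lemma is a form of the divisor argument in \cite{B89,B93,KV}.

\begin{lemma}\label{L:sieve}
Let $\mathcal Q\subset[1,2Q]$ be a set of integers and let $\delta\geq N^{-3}$. Let $X$ be a finite multiset in $\T$ with at most $\nu$ points in any arc of length $\delta$. Put $S(\xi):=\sum_{x\in X}e(\xi x)$, and let $d_{\mathcal Q}(\xi)$ be the number of divisors of $\xi$ in $\mathcal Q$. Then
\begin{align}
\sum_{q\in\mathcal Q}\#\{(x,x')\in X^2&:\|q(x-x')\|\leq Q\delta\}\notag\\
&\lesssim|\mathcal Q|\,Q\delta\,|X|^2+Q\delta\sum_{1\leq\xi\leq1/\delta}d_{\mathcal Q}(\xi)|S(\xi)|^2\label{E:sieve1}\\
&\les|\mathcal Q|\,Q\delta\,|X|^2+\nu Q|X|.\notag
\end{align}
\end{lemma}

\begin{proof}
The first bound is trivial if $Q\delta>\frac12$. Otherwise, put $J=\lfloor\frac1{2Q\delta}\rfloor$ and use the Fej\'er majorant
\begin{equation}\label{E:Fejer}
\chi_{\{\|y\|\leq1/(2J)\}}\lesssim\frac1J\sum_{|i|<J}\Bigl(1-\frac{|i|}J\Bigr)e(iy).
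\end{equation}
The second bound follows from the divisor bound and the large sieve inequality $\sum_{1\leq\xi\leq1/\delta}|S(\xi)|^2\lesssim\delta^{-1}\nu|X|$; see \cite[Chapter~7]{IK}.
\end{proof}

The next fact is standard in the geometry of numbers; see \cite[Chapter~3]{TV}.

\begin{lemma}\label{L:lattice}
Let $d\leq3$. If a symmetric convex body $\mathcal B\subset\R^d$ contains $d$ linearly independent points of a lattice $\Lambda$, then $|\mathcal B\cap\Lambda|\lesssim\operatorname{vol}(\mathcal B)/\operatorname{covol}(\Lambda)$. In particular, any symmetric convex body $\mathcal B\subset\R^2$ contains $O(1+\operatorname{vol}(\mathcal B))$ primitive points of $\Z^2$.
\end{lemma}

The last lemma removes common factors from families of denominators. The maximization in its proof is a simple relative of the one used for GCD graphs in \cite{KM}. For a set $I$ of pairs $(z,q)$, we write $I_z:=\{q:(z,q)\in I\}$.

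\begin{lemma}\label{L:pieces}
Let $Z$ be a finite set, $Q\leq N$, and $I\subset Z\times\{q\sim Q\}$. Let $\pi_1,\dots,\pi_J$, with $J\leq5$, and $g$ be functions of the triples $(z,q,D)$ with $(z,q)\in I$ and $D\mid q$. Assume that $\pi_1=z$ and that $g$ takes values in $[1,2Q]$. Then $I$ can be partitioned into $\les1$ pieces $I'$, each equipped with a function $D(z)$, such that:
\begin{enumerate}
\item[(i)] $D(z)\mid q$ for all $(z,q)\in I'$.
\item[(ii)] With $D=D(z)$, the nonempty fibres of each $\pi_i$ in $I'$ have the same size up to a factor $(\log N)^{O(1)}$, and $g$ varies on $I'$ by less than a factor $2$.
\item[(iii)] For every $z$ and every integer $1\leq u\leq2Q$,
$$
\#\{q\in I'_z:\gcd(q/D(z),u)>G\}\leq G^{-\eta/2}|I'_z|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find one piece with $|I'|\ges|I|$, for then we can remove it and repeat. Choose $D(z)$ to maximize $D^\eta\,\#\{q\in I_z:D\mid q\}$, and let $I^1$ consist of the pairs with $D(z)\mid q$. Then $|I^1|\geq(2Q)^{-\eta}|I|$, and by maximality
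\begin{equation}\label{E:spread}
\#\{q\in I^1_z:dD(z)\mid q\}\leq d^{-\eta}|I^1_z|\qtq{for all}d\geq1.
\end{equation}
By dyadic pigeonholing, there is $I^2\subset I^1$ with $|I^2|\geq|I^1|/A$, where $A=(\log N)^{O(1)}$, with two properties: $g$ lies in one dyadic interval on $I^2$, and each fibre of $\pi_i$ in $I^1$ that meets $I^2$ has size in a fixed interval $[s_i,2s_i)$. There are at most $|I^1|/s_i$ such fibres.

Now delete from $I^2$, one after another, any fibres of any $\pi_i$ in which fewer than $s_i/(10A)$ elements remain. At most half of $I^2$ is lost. The remainder $I'$ satisfies (i) and (ii). Summing \eqref{E:spread} over the divisors $d>G$ of $u$ gives (iii).
\end{proof}

\section{Scale invariant maximal estimates}

In this section we derive Theorem~\ref{T:max} from a counting statement. Let
$$
K_N(t,x):=\sum_{\xi\in\Z}\phi(\xi/N)^2e(\xi x-\xi^2t).
$$
For each $t$, use Dirichlet's lemma to choose a reduced fraction $\frac aq$ with $q\leq N$ and $|t-\frac aq|\leq\frac1{qN}$. We call $h:=q(1+N^2|t-\frac aq|)\leq2N$ the \emph{height} of $t$. The following bound is classical; compare \cite[Lemma~2.2]{KV} and \cite[Section~2]{Demeter}.

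\begin{lemma}[Kernel bound]\label{L:kernel}
For every $A>0$,
$$
|K_N(t,x)|\lesssim_A Nh^{-1/2}\bigl(1+N\|qx\|/h\bigr)^{-A}.
$$
\end{lemma}

\begin{proof}
Put $\beta=t-\frac aq$. Poisson summation in residue classes modulo $q$ writes $K_N$ as a sum over $b\in\Z$ of normalized Gauss sums, each $O(q^{-1/2})$, times the integrals $\int\phi(\xi/N)^2e(\xi(x-\frac bq)-\beta\xi^2)\,d\xi$. By van der Corput's lemma and integration by parts, such an integral is
$$
O_A\bigl(N(1+N^2|\beta|)^{-1/2}(1+N|qx-b|/h)^{-A-2}\bigr).
$$
Since $N/h\geq\frac12$, we can sum over $b$.
\end{proof}

The heart of the paper is the following bound for the number of nearly rational differences between points with separated positions. It is proved in Sections~\ref{S:inverse}--\ref{S:count}.

\begin{proposition}[Counting estimate]\label{P:count}
Let $Q,W\geq1$ and $1\leq M\leq QW\leq N$. Let $Z_1,Z_2\subset\T^2$ each consist of at most $M$ points $(t,x)$ whose $x$-coordinates are $\frac1{QW}$-separated. Call a pair $((t,x),(t',x'))\in Z_1\times Z_2$ \emph{resonant} if there is a reduced fraction $\frac aq$ with $q\sim Q$ such that
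$$
\bigl\|t-t'-\tfrac aq\bigr\|\leq(QW)^{-2}\qtq{and}\|q(x-x')\|\leq W^{-1}.
$$
If there are at least $M^2/\kappa$ resonant pairs, then $M\les(\kappa^2Q)^{7/6}$.
\end{proposition}

Fix $f$ with $\|f\|_{L^2}=1$. Let $M(\lambda)$ be the number of $\frac1N$-arcs on which $\mathcal MP_{\leq N}f$ exceeds $\lambda$ somewhere, and put $\mu:=N/\lambda^2$. By Cauchy--Schwarz, $M(\lambda)=0$ unless $\mu\gtrsim1$.

Choose a set $Z$ of $M\geq M(\lambda)/3$ points $z=(t,x)$, with $\frac1N$-separated positions, at which $|e^{it\Delta}P_{\leq N}f(x)|>\lambda$. Sum these values with suitable unimodular coefficients and apply Cauchy--Schwarz in $\xi$. This gives
\begin{equation}\label{E:TT}
\lambda^2M^2\leq\sum_{z,z'\in Z}|K_N(z-z')|.
\end{equation}

\begin{lemma}\label{L:level}
We have $M(\lambda)\les\mu^{7/3}$.
\end{lemma}

\begin{proof}
Since $M\leq N$, we may assume $\lambda\geq1$. By Lemma~\ref{L:kernel}, the pairs with $\|q(x-x')\|>Gh/N$ contribute at most $\frac12M^2$ to \eqref{E:TT}. Hence there are dyadic $Q\leq H$ such that the number of pairs with
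$$
q\sim Q,\qquad H\leq h<2H,\qquad\|q(x-x')\|\leq2GH/N
$$
equals $M^2/\kappa$, where $\kappa\geq1$ and $\kappa^2H\les\mu$.

Put $W=N/(2GH)$ and $J=\lceil N/(QW)\rceil\les H/Q$. If $W<1$ or $M<J$, then $M\les H\les\mu$ and we are done. Otherwise, the pairs above are resonant, because $|t-t'-\frac aq|\leq2H/(QN^2)\leq(QW)^{-2}$.

List $Z$ in the cyclic order of its positions and put $M'=\lfloor M/J\rfloor\leq QW$. Split the first $JM'$ points according to their index modulo $J$, and treat the others as singletons. This yields at most $2J$ sets, each having at most $M'$ points with $\frac1{QW}$-separated positions. Some pair of these sets has at least $(M')^2/(4\kappa)$ resonant pairs. By Proposition~\ref{P:count},
\[
M\les\tfrac HQ(\kappa^2Q)^{7/6}\leq(\kappa^2H)^{7/6}\les\mu^{7/3}.\qedhere
\]
\end{proof}

The loss hidden in $\les$ matters only for the largest values of $\lambda$. We remove it as in \cite{B93,KV}, but working in space rather than time. According to \cite{Demeter}, Barron also applied the argument of \cite{B93} in the space variable.

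\begin{lemma}\label{L:top}
If $\mu\leq N^{1/5}$, then $M(\lambda)\lesssim\mu^{7/3}$.
\end{lemma}

\begin{proof}
Let $\mathcal Q=[1,2H]\cap\Z$. By \cite[Lemma~4.28]{B89} or \cite[Lemma~2.7]{KV}, for any $A,\eps>0$, the number of $1\leq\xi\leq N$ with more than $D$ divisors $q\sim Q$ is $O_{A,\eps}(D^{-A}Q^\eps N)$. It follows that $\sum_{\xi\leq N}d_{\mathcal Q}(\xi)^l\lesssim_{l,\eps}H^\eps N$ for every $l\geq1$. H\"older's inequality, the large sieve, and the bound $|S|\leq M$ then give, for the positions of $Z$,
$$
\sum_{1\leq\xi\leq N}d_{\mathcal Q}(\xi)|S(\xi)|^2\lesssim_\eps(HM)^\eps NM.
$$
Let $B\geq1$. By \eqref{E:sieve1}, the number of pairs with $\|q(x-x')\|\leq BH/N$ for some $q\leq2H$ is $O_\eps(BH^2M^2/N+B(HM)^{1+\eps})$.

For a large constant $C$, the pairs of height at least $C\mu^2$ contribute at most $\frac12\lambda^2M^2$ to \eqref{E:TT}. For the other pairs we use Lemma~\ref{L:kernel} and sum over dyadic $B$ and $H\leq C\mu^2$. We obtain
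$$
M^2/\mu\lesssim_\eps\mu^3M^2/N+\mu^{1+2\eps}M^{1+\eps}.
$$
For large $N$ the first term on the right can be absorbed. Thus $M^{1-\eps}\lesssim_\eps\mu^{2+2\eps}$, and it suffices to fix a small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:max}]
Fix $\frac{14}3<p_0<p$. We use Lemma~\ref{L:top} when $\mu\leq N^{1/5}$, and otherwise Lemma~\ref{L:level} with $\eta$ small in terms of $p_0$. This gives $M(\lambda)\lesssim(N/\lambda^2)^{p_0/2}$ for all $\lambda$; for bounded $N$ the same bound is trivial. Integrating against $p\lambda^{p-1}$ over $0<\lambda\lesssim N^{1/2}$, we find
\begin{equation}\label{E:discrete}
\sum_{\frac1N\text{-arcs }\omega}\ \sup_{x\in\omega}\,[\mathcal MP_{\leq N}f(x)]^p\lesssim_pN^{p/2}\|f\|_{L^2}^p.
\end{equation}
In particular, $\|\mathcal MP_Nf\|_{L^p}\lesssim N^{s_p}\|P_Nf\|_{L^2}$ with $s_p=\frac12-\frac1p$.

So for any measurable function $t(x)$, the linear map $f\mapsto(e^{it(x)\Delta}f)(x)$ is bounded from $B^{s_p}_{2,1}$ to $L^p$, uniformly in the choice of $t(x)$. This holds for an open range of $p$. Real interpolation therefore improves $B^{s_p}_{2,1}$ to $B^{s_p}_{2,p}$, which contains $H^{s_p}$.
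\end{proof}

\section{An inverse theorem for simultaneous approximation}\label{S:inverse}

Here we study integers $a\sim Q$ that serve as denominators for many of the same real numbers $y$. Let $W\geq4$ and $QW\leq N$. For $|y|\leq\frac12$ with $\|ay\|\leq1/W$, let $c(a,y)$ be the integer nearest to $ay$.

Fix $q\sim Q$. Let $\mathcal Y$ be a multiset in $[-\frac12,\frac12]$, with at most $\nu$ points in any interval of length $\frac1{QW}$, such that $\|qy\|\leq1/W$ for all $y\in\mathcal Y$. When also $\|ay\|\leq1/W$, we put
$$
\sigma(a,y):=q\,c(a,y)-a\,c(q,y),\qtq{so that}|\sigma(a,y)|\leq4Q/W.
$$
The value of $\sigma(a,y)$ determines $c(q,y)$ modulo $q/\gcd(a,q)$. In turn, $c(q,y)$ confines $y$ to an interval of length $\frac2{QW}$. Hence
\begin{equation}\label{E:fibre}
\text{if $\gcd(a,q)\leq G$, then $\sigma(a,\cdot)$ takes each value $\les\nu$ times on $\mathcal Y$.}
\end{equation}

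\begin{lemma}[Inverse theorem]\label{L:inverse}
Let $j\in\{2,3\}$ and $|\mathcal Y|\leq\rho$. Let $\mathcal A$ be a set of at most $R$ integers $a\sim Q$, all nearly coprime to $q$. Suppose that $\Gamma\subset\mathcal A\times\mathcal Y$ has $|\Gamma|\geq R\rho/k$ and that
$$
\|ay\|\leq1/W,\qquad\sigma(a,y)\neq0,\qquad\gcd(a,c(a,y))\leq g_0\qtq{for all}(a,y)\in\Gamma.
$$
Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $W\les k$.
\item[(b)] $R\les k^2Q/W^2$ if $j=2$, and $R\rho\les k^6\nu Q/W^2$ if $j=3$.
\item[(c)] There is $\theta\in\R$ such that, for $\ges R/k$ elements $a\in\mathcal A$, some $c\in\Z$ satisfies
$$
|a\theta-c|\les\frac{k^j\nu}{W\rho}\qtq{and}\gcd(a,c)\leq Gg_0.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
After pigeonholing and replacing $k$ by $Gk$, we may assume that $\gamma:=\gcd(q,c(q,y))$ is the same for all $y\in\mathcal Y$.

Regard $\Gamma$ as a bipartite graph, and let $b(a_1,\dots,a_l)$ be the number of common neighbours of $a_1,\dots,a_l$. Put
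$$
\Sigma_l:=\sum_{a_1,\dots,a_l}b(a_1,\dots,a_l)=\sum_y\deg(y)^l.
$$
By H\"older's inequality,
\begin{equation}\label{E:moments}
\Sigma_j\geq\rho(R/k)^j\qtq{and}\Sigma_3\geq(R/k)\Sigma_2.
\end{equation}
A \emph{configuration} is a tuple $(a_1,\dots,a_j;y_1,\dots,y_j)$, with repetitions allowed, such that every $(a_i,y_l)$ lies in $\Gamma$. We give it the weight $b(a_1,\dots,a_j)^{1-j}$, so that the total weight is $\Sigma_j$. By \eqref{E:moments}, the configurations violating
\begin{equation}\label{E:b1}
b(a_1,\dots,a_j)\geq\frac\rho{100k^j}
\end{equation}
have weight at most $\Sigma_j/100$.

Given $y_1$ and $y_2$, write $w(a):=(a,c(a,y_1),c(a,y_2))\in\Z^3$. Let $\mathbf M$ be the matrix with rows $w(q),w(a_1),w(a_2)$. Then
\begin{equation}\label{E:minor}
[a_1,a_2;y_1,y_2]:=\det\mathbf M=\frac{\sigma(a_1,y_1)\sigma(a_2,y_2)-\sigma(a_1,y_2)\sigma(a_2,y_1)}q,
\end{equation}
which is $O(Q/W^2)$. We call a configuration \emph{singular} if all of its minors $[a_i,a_{i'};y_l,y_{l'}]$ vanish.

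\smallskip
\noindent\textbf{Case I: the singular configurations have weight at least $\Sigma_j/2$.}
There are $\Sigma_j$ tuples $(a_1,\dots,a_j;y_1)$, and each carries weight one, spread evenly over its extensions. So for at least a third of them, $[a_1,a_2;y_1,y_2]=0$ for at least a quarter of the common neighbours $y_2$. After discarding the tuples that violate \eqref{E:b1} or have $\deg(y_1)<R/(100k)$, at least $\Sigma_j/4$ remain. We can therefore fix $(a_1,y_1)\in\Gamma$ and find $\gtrsim R/k$ elements $a$ for each of which $[a_1,a;y_1,y]=0$ for $\gtrsim\rho/k^j$ points $y$.

All values of $\sigma$ are divisible by $\gamma$. Define $d$ by
$$
\gamma d=\gcd\bigl(\sigma(a_1,y_1),\sigma(a,y_1)\bigr).
$$
Since $\sigma(a_1,y_1)\neq0$, we may keep $\ges R/k$ elements $a$ that share the same $d$. For such $a$ and $y$, \eqref{E:minor} shows that
$$
\bigl(\sigma(a_1,y),\sigma(a,y)\bigr)=\frac{l}{d}\bigl(\sigma(a_1,y_1),\sigma(a,y_1)\bigr)
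$$
for some integer $l\neq0$. By \eqref{E:fibre} applied to $a_1$, some $y$ has $|l|\ges\rho/(k^j\nu)$. Thus
\begin{equation}\label{E:small sigma}
\frac{|\sigma(a,y_1)|}{dq}\les\frac{k^j\nu}{W\rho}.
\end{equation}

The lattice $\{(u,v)\in\Z^2:\gamma d\mid qv-u\,c(q,y_1)\}$ has index $d$. It contains $(u,c(u,y_1))$ for $u=q$, for $u=a_1$, and for each of our elements $u=a$. It therefore has a basis $(\gamma',s)$, $(0,d/\gamma')$ in which $\gamma'$ divides $\gcd(q,a_1)$, so that $\gamma'\leq G$. Expanding $(a,c(a,y_1))$ in this basis gives an integer $c$ with $\gamma'c(a,y_1)=as+cd$. Hence $\gcd(a,c)\leq Gg_0$, and
$$
c-a\theta=\frac{\gamma'\sigma(a,y_1)}{dq},\qtq{where}\theta:=\frac1d\Bigl(\frac{\gamma'c(q,y_1)}q-s\Bigr).
$$
Together with \eqref{E:small sigma}, this proves (c).

\smallskip
\noindent\textbf{Case II: $j=2$ and the nonsingular configurations have weight at least $\Sigma_2/2$.}
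By \eqref{E:moments} and \eqref{E:b1}, there are $\gtrsim R^2\rho^2/k^4$ nonsingular configurations. If $(y_1,y_2)$ occurs in one of them, then the body
$$
\{(u,v_1,v_2):|u|\leq2Q,\ |v_1-uy_1|\leq1/W,\ |v_2-uy_2|\leq1/W\}
$$
contains three independent integer points. By Lemma~\ref{L:lattice}, $y_1$ and $y_2$ then have $O(Q/W^2)$ common neighbours. So $R^2\rho^2/k^4\lesssim\rho^2(Q/W^2)^2$, which is (b).

\smallskip
\noindent\textbf{Case III: $j=3$ and the nonsingular configurations have weight at least $\Sigma_3/2$.}
By symmetry, configurations of total weight at least $\Sigma_3/18$ have $[a_1,a_2;y_1,y_2]$ nonzero and largest in modulus among their nine minors. Call such a configuration \emph{good} if it also satisfies \eqref{E:b1} and
\begin{equation}\label{E:b2}
b(a_1,a_2,a_3)\geq\frac{b(a_1,a_2)}{100k}.
\end{equation}
By \eqref{E:moments}, the configurations violating \eqref{E:b2} have weight at most $\Sigma_3/100$. So the good ones have weight $\gtrsim\Sigma_3$.

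Fix a \emph{base} $(a_1,a_2;y_1,y_2)$, and consider the pairs $(a,y)=(a_3,y_3)$ that complete it to a good configuration. Let $\mathcal A_0$ and $\mathcal Y_0$ consist of the $a$ and the $y$ that occur. Let $v(y)$ be the column vector with entries $c(q,y)$, $c(a_1,y)$, $c(a_2,y)$. The expression $w\mathbf M^{-1}v\bmod1$ is a perfect pairing between the groups
$$
\mathbb G:=\Z^3/\Z^3\mathbf M\qtq{and}\mathbb G^*:=\Z^3/\mathbf M\Z^3,
$$
which have order $|\det\mathbf M|\lesssim Q/W^2$.

Let $a\in\mathcal A_0$ and write $w(a)=\lambda_0w(q)+\lambda_1w(a_1)+\lambda_2w(a_2)$. Cramer's rule and the maximality of the base minor give $|\lambda_1|,|\lambda_2|\leq1$. The first coordinate then gives $\lambda_0=O(1)$. So the map $w:\mathcal A_0\to\mathbb G$ is $O(1)$-to-one. The same argument for columns shows that $v:\mathcal Y_0\to\mathbb G^*$ is $O(\nu)$-to-one. Moreover, for a good pair,
$$
w(a)\mathbf M^{-1}v(y)=\lambda_0c(q,y)+\lambda_1c(a_1,y)+\lambda_2c(a_2,y)=ay+O(1/W),
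$$
which is within $O(1/W)$ of an integer.

We exploit this with Vinogradov's bilinear estimate. The smallest elementary divisor of $\mathbf M$ divides $\gcd(q,a_1)$, so it is at most $G$. Hence multiplication by $i\neq0$ on $\mathbb G$ has a kernel of size at most $G\gcd(i,\det\mathbf M)^2$. For any $F:\mathcal A_0\to[0,\infty)$, Cauchy--Schwarz and Plancherel give
$$
\Bigl|\sum_{a\in\mathcal A_0}\sum_{y\in\mathcal Y_0}F(a)\,e\bigl(i\,w(a)\mathbf M^{-1}v(y)\bigr)\Bigr|\les\gcd(i,\det\mathbf M)\Bigl(\frac{\nu Q|\mathcal Y_0|}{W^2}\Bigr)^{1/2}\|F\|_{\ell^2}.
$$
The average of $\gcd(i,\det\mathbf M)$ over $1\leq i\leq J$ is at most the number of divisors of $\det\mathbf M$. Also, $|\mathcal Y_0|\leq b(a_1,a_2)$. So \eqref{E:Fejer}, with $J$ comparable to $W$, yields
$$
\sum_{(a,y)\text{ good}}F(a)\les\frac{b(a_1,a_2)}W\|F\|_{\ell^1}+\Bigl(\frac{\nu Q\,b(a_1,a_2)}{W^2}\Bigr)^{1/2}\|F\|_{\ell^2}.
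$$

Take $F(a)=b(a_1,a_2,a)^{-2}$ and sum over all bases. The left side becomes $\gtrsim\Sigma_3$. For fixed $a_1,a_2$, a given $a$ occurs for at most $b(a_1,a_2,a)^2$ pairs $(y_1,y_2)$. Using \eqref{E:b1} and \eqref{E:b2}, we get
$$
\sum_{y_1,y_2}\|F\|_{\ell^1}\leq R\qtq{and}\sum_{y_1,y_2}\|F\|_{\ell^2}^2\lesssim\frac{Rk^4}{\rho\,b(a_1,a_2)}.
$$
There are at most $b(a_1,a_2)^2$ pairs $(y_1,y_2)$. Cauchy--Schwarz and \eqref{E:moments} now show that
$$
\Sigma_3\les\Bigl[\frac RW+k^2\Bigl(\frac{\nu QR}{W^2\rho}\Bigr)^{1/2}\Bigr]\Sigma_2\leq\Bigl[\frac kW+k^3\Bigl(\frac{\nu Q}{W^2R\rho}\Bigr)^{1/2}\Bigr]\Sigma_3.
$$
Thus (a) or (b) holds.
\end{proof}

\section{Counting triangles}\label{S:triangle}

This section involves only the time variable. We begin with the congruence that governs triangles.

\begin{lemma}\label{L:congruence}
Let $1\leq q\leq2N$, let $a,c,c'\in\Z$, and let $\eps,\beta>0$. The number of pairs $(u,v)$ modulo $q$ with $\gcd(v,q)\leq G$ and
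$$
0<\|cu/q\|\leq\eps,\qquad0<\|c'v/q\|\leq\eps,\qquad0<\|auv/q\|\leq\beta
$$
is $\les\beta q\,\bigl(\eps^2q+\gcd(c,q)\bigr)$.
\end{lemma}

\begin{proof}
Write $c/q=c_1/d_1$ and $c'/q=c_2/d_2$ in lowest terms, and put $L=\operatorname{lcm}(d_1,d_2)$. Let $e_1$ be a residue of least modulus of $c_1u$ modulo $d_1$, and $e_2$ one of $c_2v$ modulo $d_2$. Then $0<|e_1e_2|\leq\eps^2d_1d_2$.

Fix $\gamma=\gcd(u,q)$; there are $\les1$ choices. The residue $uv\bmod q$ lies in a group of order $q/\gamma$, which $x\mapsto ax/q$ maps onto a finite subgroup of $\T$ with fibres of equal size. So the third condition leaves at most $2\beta q/\gamma$ values of $uv\bmod q$. Fix one of them. Since
$$
e_1e_2\equiv c_1c_2uv\pmod{\gcd(d_1,d_2)},
$$
there are $O(1+\eps^2L)$ choices for $e_1e_2$. The divisor bound then leaves $\les1+\eps^2L$ choices for the pair $(u\bmod d_1,\,v\bmod d_2)$.

Now $uv$ and $v$ are both known modulo $d_2$, so $u$ is known modulo $d_2$ up to at most $G$ choices. This leaves at most $Gq/L$ values of $u$. For each of them, there are at most $\gamma$ values of $v$. It remains to multiply these counts and to note that $q/L\leq\gcd(c,q)$.
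\end{proof}

Let $W\geq4$, $QW\leq N$, and $N^{-2}\leq\delta\leq(QW)^{-2}$. A set of \emph{incidences} $(t,q)\in\T\times\{q\sim Q\}$ is partitioned into \emph{lines} as follows: two incidences lie on the same line if they have the same denominator $q$ and their values of $qt$ lie in the same $Q\delta$-arc.

Distinct fractions with denominators $u,v\sim Q$ are more than $2\delta$ apart. Therefore
\begin{equation}\label{E:two lines}
\|u\tau\|\leq Q\delta\ \text{ and }\ \|v\tau\|\leq Q\delta\quad\Longrightarrow\quad\operatorname{dist}\bigl(\tau,\tfrac1{\gcd(u,v)}\Z\bigr)\leq\delta.
\end{equation}
In particular, two lines with nearly coprime denominators have few separated times in common.

\begin{proposition}[Lines with denominators in Bohr sets]\label{P:lines}
Let $T\subset\T$ be $\frac\delta2$-separated, with $|T|\leq\frac1{Q\delta}$. For each $t\in T$, let $\Theta_t$ be a set of at most $n$ real numbers. Let $I\subset T\times\{q\sim Q\}$, and suppose that for each $(t,q)\in I$ there are $\theta\in\Theta_t$ and $c\in\Z$ with
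$$
|q\theta-c|\leq\eps\qtq{and}\gcd(q,c)\leq g_0.
$$
If every line $\ell$ of $I$ has $|\ell|\leq r$, then $\sum_\ell|\ell|^2\les n|T|B$, where
$$
B:=g_0r+n\eps Q+(n|T|)^{1/2}\frac{\eps Q}W+(n|T|\eps Q)^{1/2}+\Bigl(\frac{n|T|\eps^2Q^3r^2}{W^2}\Bigr)^{1/4}.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: removing common factors.}
Choose one pair $(\theta,c)$ for each incidence, and regard the incidence as belonging to the \emph{marked point} $p=(t,\theta)$. There are at most $n|T|$ marked points. Apply Lemma~\ref{L:pieces}, with $\pi_2$ recording the line together with $D$, and with $g=\gcd(q/D,c)$.

In a given piece, let $R_1$ and $r_1\leq r$ be the largest fibre sizes of $\pi_1$ and $\pi_2$. On any one line, $D$ takes $\les1$ values, because it divides $q$. By Cauchy--Schwarz, it is therefore enough to prove
\begin{equation}\label{E:goal}
R_1r_1\les B.
\end{equation}

Fix one value of $D$, and let $\mathcal P$ be the set of marked points of the piece that have this value. Replace $(t,\theta,q)$ by $(Dt,D\theta,q/D)$, and write $t_p,\theta_p$ for the new coordinates of $p$. Put $Q_1=Q/D$ and $\delta_1=D\delta\leq(Q_1W)^{-2}$. The lines are unchanged, since $Q_1\delta_1=Q\delta$. We now have the following properties:
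\begin{itemize}
\item Each point has $\approx R_1$ denominators, and each line has $\approx r_1$ points.
\item For any $q\sim Q_1$, at least half of the denominators at each point are nearly coprime to $q$.
\item All incidences satisfy $g\leq\gcd(q,c)<2g$, for some fixed $1\leq g\leq g_0$.
\item An arc of length $\delta_1$ contains $t_p$ for $O(nD)$ points $p$, and for $O(D)$ points having any given denominator.
\end{itemize}

The denominators at $p$ give distinct integer points of the body
$$
\mathcal B_p:=\{(u,c):|u|\leq2Q_1,\ |u\theta_p-c|\leq\eps\}.
$$
Their primitive parts lie in $g^{-1}\mathcal B_p$, and each primitive vector accounts for $O(g)$ of them. By Lemma~\ref{L:lattice}, $R_1\les g+\eps Q_1/g$. If $\eps Q_1\leq g^2$, then $R_1r_1\les g_0r$ and we are done. So we may assume that
\begin{equation}\label{E:h0}
R_1\les h_0:=\eps Q_1/g\qtq{and}h_0\geq1.
\end{equation}
Applying Lemma~\ref{L:lattice} to the lattice $h\Z\times\Z$, we also find that
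\begin{equation}\label{E:multiples}
\text{each point has $O(g+\eps Q_1/h)$ denominators divisible by $h$.}
\end{equation}

\smallskip
\noindent\textbf{Step 2: edges of small order.}
An \emph{edge} is a line together with an ordered pair of points $p,p'$ on it. There are $\approx|\mathcal P|R_1r_1$ edges. If the line has denominator $q$, then $\|t_p-t_{p'}-\frac aq\|\leq\delta_1$ for some integer $a$. We call $h=q/\gcd(a,q)$ the \emph{order} of the edge.

Let $1\leq H\leq\min\{h_0,2Q_1\}$. Then $H\delta_1|\mathcal P|\leq2n$. By Lemma~\ref{L:sieve}, there are $\les nDH|\mathcal P|$ triples $(p,p',h)$ with $h\sim H$ and $\|h(t_p-t_{p'})\|\leq2H\delta_1$. By \eqref{E:multiples}, each of them arises from $O(\eps Q_1/H)$ edges. Summing over dyadic $H$, we see that $\les n\eps Q|\mathcal P|$ edges have order at most $h_0$.

Thus either $R_1r_1\les n\eps Q$, and we are done, or at least half of the edges have order greater than $h_0$. We assume the latter.

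\smallskip
\noindent\textbf{Step 3: many triangles.}
Consider paths $(p,\ell_1,p',\ell)$ in which $(p,\ell_1,p')$ is an edge of order greater than $h_0$, and $\ell$ is a line through $p'$ whose denominator is nearly coprime to that of $\ell_1$. There are $\ges|\mathcal P|R_1^2r_1$ such paths and $\les|\mathcal P|^2R_1/r_1$ possible ends $(p,\ell)$. By Cauchy--Schwarz, there are $\ges R_1^3r_1^3$ pairs of paths
$$
(p,\ell_1,p',\ell),\qquad(p,\ell_2,p'',\ell)
$$
with the same ends. So we can fix an edge $(p,\ell_1,p')$, with fraction $\frac aq$ and order $h>h_0$, that is completed in this way by $\ges R_1^2r_1^2/|\mathcal P|$ triples $(\ell_2,\ell,p'')$.

\smallskip
\noindent\textbf{Step 4: few triangles.}
Let $u$ and $v$ be the denominators of $\ell_2$ and $\ell$. Then $v$ is nearly coprime to both $q$ and $u$. The pair $(u,v)$ determines the two lines, and by \eqref{E:two lines} it leaves $\les D$ choices for $p''$. Note also that $u,v\sim Q_1$ are determined by their residues modulo $q$.

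Let $c$ and $c'$ be the integers attached to the incidences $(p,q)$ and $(p',q)$. Since $q$ and $u$ are both denominators at $p$, and $q$ and $v$ are both denominators at $p'$, we have
$$
\|cu/q\|\leq4\eps\qtq{and}\|c'v/q\|\leq4\eps.
$$
Moreover,
$$
\|auv/q\|\leq v\|u(t_p-t_{p''})\|+u\|v(t_{p''}-t_{p'})\|+uv\delta_1\leq8Q_1^2\delta_1\leq8W^{-2}.
$$
By Lemma~\ref{L:congruence}, there are $\les(\eps^2Q_1^2+gQ_1)/W^2$ pairs $(u,v)$ for which none of these three quantities vanishes.

If the first vanishes, there are $O(g)$ choices for $u$. If the second vanishes, there are $O(g)$ choices for $v$. If the third vanishes, then $u$ is divisible by $h/\gcd(h,v)\geq h_0/G$, so \eqref{E:multiples} leaves $\les g$ choices of $u$ for each $v$. By \eqref{E:h0}, these three cases contribute $\les gR_1\les\eps Q_1$ pairs.

Comparing with Step~3, and using $DQ_1=Q$ and $|\mathcal P|\leq n|T|$, we obtain
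$$
R_1^2r_1^2\les n|T|\Bigl(\frac{\eps^2Q^2}{W^2}+\eps Q+\frac{gQ}{W^2}\Bigr).
$$
If one of the first two terms is largest, this gives \eqref{E:goal}. If the last is largest, we multiply by the bound $R_1^2r_1^2\les\eps^2Q^2r^2/g^2$ from \eqref{E:h0} and again obtain \eqref{E:goal}.
\end{proof}

\section{Proof of the counting estimate}\label{S:count}

We now work in the setting of Proposition~\ref{P:count}. Put
$$
U:=M^{1/7}\qtq{and}\delta:=(QW)^{-2}.
$$
The claim is equivalent to $M\les U\kappa^2Q$. Since $M\leq QW$, we may assume that
\begin{equation}\label{E:W large}
W\geq G^{C_*}U\kappa^2
\end{equation}
for a large absolute constant $C_*$.

Let $Z$ be either $Z_1$ or $Z_2$. For $z=(t,x)\in Z$, $q\sim Q$, and $D\mid q$, let $\tau$ be the left endpoint of the $D\delta$-arc containing $Dt$. We attach to $(z,q,D)$ its
\begin{itemize}
\item \emph{cluster}: the pair $(D,\tau)$;
\item \emph{class}: the cluster, $q$, and the $\frac1W$-arc containing $qx$;
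\item \emph{line}: $D$, $q$, and the $Q\delta$-arc containing $\frac qD\tau$.
\end{itemize}
Apply Lemma~\ref{L:pieces} to all of $Z\times\{q\sim Q\}$, with $g=1$ and the following five maps: the point, the cluster, the cluster together with $q$, the class, and the line. In a given piece, define the following maxima:
\begin{itemize}
\item $R$, the number of denominators at a point;
\item $m$, the number of points in a cluster;
\item $m'$, the number of points in a cluster that have a given denominator;
\item $\rho$, the number of points in a class;
\item $r$, the number of clusters on a line.
\end{itemize}
Whenever one of these counts is nonzero, it is within a factor $(\log N)^{O(1)}$ of its maximum. Clearly $\rho\leq m'\leq m$. Put
$$
k:=\frac m\rho,\qquad n:=\frac{m^2}{m'\rho}\geq k,\qquad Y:=\frac{Rr\rho}Q.
$$
Each cluster uses $\approx Rm/m'=Rn/k$ denominators in total.

\begin{lemma}\label{L:one piece}
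There is an absolute constant $C_0$ such that every piece with $W\geq G^{C_0}U(k^2+n)$ satisfies $Y\les Un$.
\end{lemma}

\begin{proof}
Fix one value of $D$ and keep only the points that have this value. From now on, denominators are divided by $D$ and positions are multiplied by $D$. Put
$$
\tilde Q=Q/D,\qquad\tilde\delta=D\delta\leq(\tilde QW)^{-2},\qquad\tilde\rho=\rho/D,\qtq{so that}Y=Rr\tilde\rho/\tilde Q.
$$
The positions now form a multiset with $O(D)$ points in any arc of length $1/(\tilde QW)$. We identify the clusters with their times $\tau$, which form a $\frac{\tilde\delta}2$-separated set $T$ with $|T|\leq M\leq1/(\tilde Q\tilde\delta)$.

Let $I$ be the set of pairs $(\tau,q)$ such that $q$ is used in the cluster $\tau$. Then $|I|\approx|T|Rn/k$. The lines of $I$ in the sense of Section~\ref{S:triangle} are the lines defined above, and each has $\approx r$ elements.

\smallskip
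\noindent\textbf{Step 1: elementary bounds.}
We claim that
\begin{equation}\label{E:basic}
k\tilde\rho|T|\les\min\{M,\tilde QW\},\qquad Y\les\tilde\rho,\qquad R\tilde\rho\les\tilde Q,\qquad r^2\les|T|.
\end{equation}
The first bound holds because $m|T|\les M\leq QW$. For the second, Lemma~\ref{L:sieve} applied to $T$ gives $|I|r\les\tilde Q|T|$, and hence $Rr\les\tilde Q$.

For the third, apply Lemma~\ref{L:sieve} to the positions in one cluster and the denominators used there. Counting pairs of points that share a class, we get
$$
mR\rho\les\frac{Rn}k\cdot\frac{m^2}W+D\tilde Qm=\frac nW\,mR\rho+D\tilde Qm.
$$
The first term on the right can be absorbed if $C_0$ is large.

For the fourth, sum Lemma~\ref{L:pieces}(iii) over the points of a cluster. This shows that at least half of the pairs of denominators used in the cluster are nearly coprime. So there are $\ges|I|^2/|T|$ triples consisting of a time and two lines through it with nearly coprime denominators. There are $\les|I|/r$ lines, and by \eqref{E:two lines} two such lines share $\les1$ times. Thus $|I|^2/|T|\les|I|^2/r^2$, which completes the proof of \eqref{E:basic}.

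It follows from \eqref{E:basic} that
\begin{equation}\label{E:chain}
Y^2\les r^2\les|T|\les\frac M{k\tilde\rho}\les\frac M{kY}.
\end{equation}
If $k\geq U$, this gives $Y\les U^2\leq Un$. If $\tilde\rho\leq G^{C_1}k$ for an absolute constant $C_1$, then $Y\les k\leq n$. So we may assume that $k<U$ and $\tilde\rho>G^{C_1}k$, with $C_1$ large. Take $j=3$ if $k\leq U^{2/3}$, and $j=2$ otherwise. In both cases,
\begin{equation}\label{E:j}
k^j\leq U^2.
\end{equation}

\smallskip
\noindent\textbf{Step 2: applying the inverse theorem.}
Fix a cluster, and let $\mathcal Q$ be any set containing at least half of its denominators. A \emph{corner} is a triple $(z,q,a)$ in which $z$ lies in the cluster and $q,a\in\mathcal Q$ are nearly coprime denominators at $z$. The denominators in $\mathcal Q$ account for a proportion $(\log N)^{-O(1)}$ of the pairs $(z,q)$ in the cluster. So Cauchy--Schwarz and Lemma~\ref{L:pieces}(iii) show that there are $\approx mR^2$ corners.

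Each corner determines two classes, and the cluster has $\les mR/\rho$ classes. By Cauchy--Schwarz again, there are
$$
\ges R^2\rho^2=mR^2D\cdot\tilde\rho/k
$$
quadruples $(z,z',q,a)$ such that $(z,q,a)$ and $(z',q,a)$ are corners with the same two classes. Let $y\in[-\frac12,\frac12)$ be the difference of the positions of $z'$ and $z$. Then $\|qy\|\leq1/W$ and $\|ay\|\leq1/W$, so $\sigma=q\,c(a,y)-a\,c(q,y)$ is defined.

By \eqref{E:fibre}, a corner and a value of $\sigma$ leave $\les D$ choices for $z'$. Since $C_1$ is large, the quadruples with $\sigma=0$ are negligible. Next, $|\sigma|\leq4\tilde Q/W$, and $\sigma$ is divisible by the product of $\gcd(q,c(q,y))$ and $\gcd(a,c(a,y))$. These two factors divide $q$ and $a$, respectively. So at a given corner, the requirement that both exceed $g_0$ leaves $\les\tilde Q/(Wg_0^2)$ nonzero values of $\sigma$. Such quadruples are also negligible once we set
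\begin{equation}\label{E:g0}
g_0^2:=G^{C_1}\frac{k\tilde Q}{W\tilde\rho}.
\end{equation}
By the symmetry between $q$ and $a$, there are $\ges R^2\rho^2$ quadruples with $\sigma\neq0$ and $\gcd(a,c(a,y))\leq g_0$.

There are at most $mR$ pairs $(z,q)$. Fixing the most frequent one, we obtain $\ges R\rho/k$ pairs $(a,y)$ to which Lemma~\ref{L:inverse} applies, with $\nu=O(D)$. Alternative (a) is excluded if $C_0$ is large.

Suppose that (b) holds with $j=3$. Then $Y\les k^6r/W^2$. By \eqref{E:chain} and $W\geq Uk^2$,
$$
Y^3\les k^{11}M/W^4\leq U^3k^3.
$$
Suppose that (b) holds with $j=2$. Then $Y\les k^2\tilde\rho r/W^2$, so \eqref{E:chain} gives both $Y^2\les k^3\tilde\rho M/W^4$ and $Y^2\les M/(k\tilde\rho)$. Multiplying these and using $k>U^{2/3}$, we get
$$
Y^4\les k^2M^2/W^4\leq U^{10}k^{-6}\leq U^4k^4.
$$
In either case the lemma is proved.

So we may assume that (c) holds for every cluster and every $\mathcal Q$. Each application places $\ges R/k$ elements of $\mathcal Q$ in one Bohr set. Apply it repeatedly, with $\mathcal Q$ the set of denominators not yet covered. After $\les n$ steps, at least half of the denominators of the cluster are covered.

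\smallskip
\noindent\textbf{Step 3: applying the triangle count.}
The covered incidences make up at least half of $I$. By Cauchy--Schwarz, their lines satisfy $\sum|\ell|^2\ges|I|r\approx n|T|Rr/k$. We apply Proposition~\ref{P:lines} to them, with $\tilde Q$ and $\tilde\delta$ in place of $Q$ and $\delta$, and with
$$
\eps\approx\frac{k^j}{W\tilde\rho}.
$$
This gives $Rr\les kB$, that is, $Y\les k\tilde\rho B/\tilde Q$.

We treat in turn the cases in which each of the five terms of $B$ is the largest. Using \eqref{E:basic}--\eqref{E:g0}, $W\geq Uk^2$, and $M=U^7$, we obtain respectively
\begin{align*}
Y^2&\les\frac{k^3\tilde\rho|T|}{\tilde QW}\les k^2,\\
Y&\les\frac{nk^{j+1}}W\leq Un,\\
Y^3&\les\frac{nk^{2j+2}|T|Y}{W^4}\les\frac{nk^7M}{W^4}\leq U^3n,\\
Y^2&\les\frac{nk^{j+2}\tilde\rho|T|}{\tilde QW}\les nk^{j+1}\leq U^2n^2,\\
Y^4&\les\frac{nk^{2j+2}(k\tilde\rho|T|)^2}{\tilde QW^4}\les\frac{nk^8M}{W^3}\leq U^4nk^2.
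\end{align*}
Since $1\leq k\leq n$, each of these implies $Y\les Un$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:count}]
Choose one piece for $Z_1$ and one for $Z_2$ so that $\ges M^2/\kappa$ resonant pairs $(z,z')$, with denominator $q$, have $(z,q)$ in the first piece and $(z',q)$ in the second. Let $E$ be the number of these pairs, and distinguish the parameters of the two pieces by subscripts. We bound $E$ in two ways.

First, all of these pairs that join two given clusters have the same denominator. Indeed, let one pair have times $t,t'$ and reduced fraction $\frac aq$, and let another have times $t_*,t_*'$ and denominator $q_*$. The values of $D$ for both clusters divide $q_*$. So each of $\|q_*(t-t_*)\|$, $\|q_*(t'-t'_*)\|$, and $\|q_*(t_*-t'_*)\|$ is at most $2Q\delta$. Hence $\|q_*a/q\|\leq8Q\delta<1/q$. Thus $q\mid q_*$, and so $q=q_*$.

It follows that two clusters are joined by $O(\min\{m_1'\rho_2,m_2'\rho_1\})$ pairs. There are $\les M/m_i$ clusters on side $i$, and therefore
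$$
\frac{m_1m_2}{m_1'\rho_2}\les\kappa\qtq{and}\frac{m_1m_2}{m_2'\rho_1}\les\kappa.
$$
In particular, $k_1,k_2\les\kappa$ and $n_1n_2\les\kappa^2$. By \eqref{E:W large}, Lemma~\ref{L:one piece} applies to both pieces.

Second, sort the pairs $(z,q)$ of each piece into cells according to $q$, the $Q\delta$-arc containing $qt$, and the $\frac1W$-arc containing $qx$. Resonant pairs join each cell to $O(1)$ cells on the other side. A cell meets $\les1$ lines, because $D\mid q$ and $\|qt-\frac qD\tau\|\leq2Q\delta$. So a cell on side $i$ has $\les r_i\rho_i$ elements, and the squares of the cell sizes sum to $\les MR_ir_i\rho_i=MQY_i$. By Cauchy--Schwarz and Lemma~\ref{L:one piece},
$$
M^2/\kappa\les E\les MQ\,(Y_1Y_2)^{1/2}\les MQ\,U(n_1n_2)^{1/2}\les MQU\kappa.
$$
Thus $M\les U\kappa^2Q$, as required.
\end{proof}

\section{Pointwise convergence}

\begin{proof}[Proof of Theorem~\ref{T:conv}]
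Let $\frac73(1-2s)<\alpha\leq1$, and choose $p>\frac{14}3$ with $\frac12-\frac\alpha p<s$. Let $\nu$ be a measure on $\T$ such that $\nu(\omega)\lesssim|\omega|^\alpha$ for all arcs $\omega$. By \eqref{E:discrete},
$$
\sum_N\|\mathcal MP_Nf\|_{L^p(d\nu)}\lesssim\sum_NN^{\frac12-\frac\alpha p}\|P_Nf\|_{L^2}\lesssim\|f\|_{H^s}.
$$
So the Borel set on which $\sum_N\mathcal MP_Nf=\infty$ is null for every such $\nu$. By Frostman's lemma its dimension is at most $\alpha$, and hence at most $\frac73(1-2s)$.

Off this set, the series $\sum_Ne^{it\Delta}P_Nf(x)$ converges uniformly in $t$, so its sum is continuous in $t$. At $t=0$ the sum equals $f(x)$ for almost every $x$.
\end{proof}

\begin{remark}
As in \cite{CLS}, the result passes to nonlinear equations. Any $u$ in Bourgain's space $X^{s,b}$ with $b>\frac12$ can be written as $u(t)=\int e(\tau t)\,e^{it\Delta}f_\tau\,d\tau$ with $\int\|f_\tau\|_{H^s}\,d\tau\lesssim\|u\|_{X^{s,b}}$. For $s>\frac27$, the argument above and Minkowski's inequality show that $u(t,x)$ is continuous in $t$ for almost every $x$. This applies in particular to the solutions of the cubic nonlinear Schr\"odinger equation on $\T$ with data in $H^s$.
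\end{remark}

\end{document}
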